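# On asymptotic stability in 2D of kinks for the $\phi^4$ model in the energy space

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the kink of the $\phi^4$ model, extended by one transversal direction, is asymptotically stable with respect to all perturbations of small energy. No symmetry, spatial decay or additional regularity is assumed. The proof rests on a virial identity in the transversal variable. Its cubic error is estimated on parabolic rectangles by means of a Darboux transformation, local smoothing along the moving interface and the Fermi golden rule.

## §1 Introduction

Let $(x,y)\in\mathbb R^2$. We study the equation
$$u_{tt}-\Delta u-u+u^3=0\tag{1.1}$$
near the kink $\operatorname{th}(x)=\tanh(2^{-1/2}x)$. The energy in excess of that of the kink is, in Bogomolny's form,
$$E=\frac12\int_{\mathbb R^2}\Big(u_t^2+u_y^2+\big(u_x-2^{-1/2}(1-u^2)\big)^2\Big)dx\,dy .$$
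A solution has *finite energy* if $E<\infty$ and $(u-\operatorname{th},u_t)$ is continuous in $t$ with values in $H^1\times L^2$ of every strip $|y|<R$. By the standard $H^1\times L^2$ theory and finite speed of propagation, such solutions are global and $E$ is conserved. Every small $H^1(\mathbb R^2)\times L^2(\mathbb R^2)$ perturbation of $(\operatorname{th},0)$ has small $E$. Our result is the following.

**Theorem 1.1.** *There is $\epsilon_0>0$ with the following property. For every finite energy solution of (1.1) with $E\le\epsilon_0^2$ there is a smooth function $s(t)$ such that, as $t\to\pm\infty$, we have $s'(t)\to0$ and, for every $R>0$,*
$$\sup_{|y|\le R}\|u(t,\cdot,y)-\operatorname{th}(\cdot-s(t))\|_{L^2(\mathbb R)}\to0,\tag{1.2}$$
$$\big\|\big(u(t)-\operatorname{th}(x-s(t)),\,u_t(t)\big)\big\|_{H^1\times L^2(|x-s(t)|<R,\ |y|<R)}\to0.\tag{1.3}$$

The exact solutions $\operatorname{th}(x-f(t-y))$, with $f'$ small in $L^2$, show that the form of the statement is forced. The convergence has no rate, it is not uniform in $y$, and $s(t)$ need not have a limit.

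Cuccagna [C] proved asymptotic stability in $\mathbb R^3$, with pointwise decay, for smooth compactly supported perturbations that are small in $H^{24}\times H^{23}$. He left dimensions 2 and 1 open. In dimension 1 orbital stability is due to [HPW]. Asymptotic stability in the energy space was proved for odd perturbations by Kowalczyk, Martel and Muñoz [KMM]; see also [KM, CM], and [DM] for long time dispersive bounds. Oddness removes both the translation mode and the threshold resonance. The energy space results without symmetry in [KMMV, CLY] exclude a resonance, and hence the $\phi^4$ model. For other models with a resonance, [PP] controls the local energy for exponentially long times.

We know of no earlier theorem, in any dimension, giving asymptotic stability of the kink of (1.1) under all small perturbations in the energy space. Theorem 1.1 does not contain the one dimensional statement conjectured in [KMM], because perturbations independent of $y$ have infinite energy. We also do not treat the energy space in 3D.

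As in [X, Ka, C] we write $u=\operatorname{th}(x-\sigma(t,y))+w$. The interface $\sigma$ solves a 1D wave equation and does not disperse. The amplitude of the internal mode solves a 1D quadratic Klein–Gordon equation, and the radiation solves a 2D one with a threshold resonance. Vector fields are not available for our data. We use instead the conservation of the transversal momentum. Its flux controls $\|u_y\|_{L^2_x}^2+\sigma_t^2$, up to a total derivative and a cubic term in $w$.

Two facts make this work. The first is that, once $\nabla_{t,y}\sigma$ is square integrable in spacetime, all the sources oscillating at the threshold frequency lie in a dual Strichartz space. So local smoothing is never needed at the resonance. The second is that the Fermi golden rule makes the $L^4$ norm of the internal mode small compared with the transversal flux. Both are contained in Proposition 5.1.

Several ideas are borrowed. The double Darboux transformation is used for kinks in [KM, CM]. Radiation damping goes back to [Si, SW], and Lemma 2.2 is the nondegeneracy condition of [KMM]. We use Shatah's nonresonance [Sh] through spacetime Fourier supports, as in [Sc]. Time dependent Morawetz weights in low dimension appear in [N]. The scheme of almost monotonicity followed by rigidity is that of Martel and Merle [MM].

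In §2 and §3 we decompose the solution, and §4 contains the linear estimates. Proposition 5.1 is proved in §5 and §6. At a first reading one can go from its statement to §7, where we prove almost monotonicity. We obtain (1.2) in §8 and (1.3) in §9.

## §2 Spectral decomposition

We rescale $(t,x,y)$ by $\sqrt2$, which leaves $E$ unchanged. The equation and the kink become
$$\square u=2u-2u^3,\qquad K(x)=\tanh x .$$
We set $\square_x=\partial_t^2-\partial_x^2$ and $\square_y=\partial_t^2-\partial_y^2$. The symbols $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ refer to $L^2_x$, while $\|\cdot\|_p$ is the $L^p$ norm in all the variables. We assume $E\le\epsilon^2$, where $\epsilon>0$ is a small constant. Implicit constants do not depend on $\epsilon$.

Throughout, $M$ is a Fourier multiplier in $x$ with a smooth symbol of order 0, $g$ is a polynomial in $K$, and $V$ is a Schwartz function. They may change from place to place.

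The linearization $H=-\partial_x^2+6K^2-2$ has eigenvalues $0$ and $3$, with eigenfunctions $K'$ and $\phi=\sqrt{3/2}\,K\operatorname{sech}x$. Its continuous spectrum is $[4,\infty)$, and $3K^2-1$ is a resonance at $4$.

**Lemma 2.1.** *Let $A=(\partial_x+K)(\partial_x+2K)=\partial_x^2+3K\partial_x+2$. Then $AH=(4-\partial_x^2)A$. The orthogonal projection onto $\{K',\phi\}^\perp$ is $A^*(4-\partial_x^2)^{-1}(1-\partial_x^2)^{-1}A$.*

*Proof.* Let $A_j=\partial_x+jK$. From $K'=1-K^2$ we get $H=A_2^*A_2$, $A_2A_2^*=A_1^*A_1+3$ and $A_1A_1^*=1-\partial_x^2$. This gives the first claim and $AA^*=(1-\partial_x^2)(4-\partial_x^2)$. Finally, $\ker A$ is spanned by $K'$ and $\phi$. ∎

**Lemma 2.2.** *We have $\Gamma:=\int e^{-i\sqrt8x}(1-\partial_x^2)^{-1}A(K\phi^2)\,dx\ne0$.*

*Proof.* Let $f=\operatorname{sech}^2x$, so that $K\phi^2=\frac32K^3f$. Then
$$A(K^3f)=15Kf^3-9Kf^2=\partial_x\big(\tfrac94f^2-\tfrac52f^3\big).$$
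From $(f^n)''=4n^2f^n-2n(2n+1)f^{n+1}$ we get $\widehat{f^2}=2\hat f$ and $\widehat{f^3}=\frac{12}5\hat f$ at $\xi=\sqrt8$. Now $\frac92-6\neq0$ and $\hat f(\xi)=\pi\xi/\sinh(\pi\xi/2)\neq0$. ∎

## §3 Modulation

Set $q=u_x-1+u^2$, so that $2E=\int(\|u_t\|^2+\|u_y\|^2+\|q\|^2)dy$. Conservation of the transversal momentum reads
$$p_t+S_y=0,\qquad p=-\langle u_t,u_y\rangle,\qquad S=\tfrac12\big(\|u_t\|^2+\|u_y\|^2-\|q\|^2\big).\tag{3.1}$$
Below, $\partial$ stands for $\partial_t$ or $\partial_y$.

**Lemma 3.1.** *For each $(t,y)$ there is a unique $\tilde\sigma$ minimizing the $L^2_x$ norm of $\tilde w=u-K(\cdot-\tilde\sigma)$. We have $\tilde w\perp K'(\cdot-\tilde\sigma)$ and*
$$\langle\partial u,K'(\cdot-\tilde\sigma)\rangle=-\mu\,\partial\tilde\sigma,\qquad \mu:=\tfrac43-\langle\tilde w,K''(\cdot-\tilde\sigma)\rangle,\tag{3.2}$$
$$\sup_{t,y}\|\tilde w\|+\sup_t\big(\|(\tilde w,\tilde w_t)\|_{H^1\times L^2(\mathbb R^2)}+\|\partial\tilde\sigma\|_{L^2_y}\big)\lesssim\epsilon,\tag{3.3}$$
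$$|\tilde\sigma(t,y)-\tilde\sigma(t',y')|\lesssim\epsilon\,(|t-t'|+|y-y'|)^{1/2}.\tag{3.4}$$

*Proof.* Fix $t$. For almost every $y$ we have $u-K\in H^1_x$, so $u$ vanishes at some point, which we translate to $0$. Then $f=u-K$ solves $f'+2Kf=q-f^2$, that is
$$f(x)=\int_0^x\frac{\cosh^2x'}{\cosh^2x}\,(q-f^2)(x')\,dx' .$$
The kernel is at most $4e^{-2|x-x'|}$. If $\|q\|$ is small, a continuity argument gives $\|f\|_{H^1}\lesssim\|q\|$.

Every unit interval contains a $y$ with $\|q\|\lesssim\epsilon$, and $\|u(y)-u(y')\|\lesssim\epsilon|y-y'|^{1/2}$. So for every $y$ the function $u$ is within $O(\epsilon)$ of the curve of kinks in $L^2_x$. There the nearest point map is well defined and smooth. Differentiating the orthogonality condition gives (3.2), and so $|\partial\tilde\sigma|\lesssim\|\partial u\|$.

The bound $\|\tilde w\|_{H^1_x}\lesssim\|q\|$ follows from the above if $\|q\|$ is small, and from $\|u_x\|^2\le\|q\|^2+\frac83$ otherwise. This proves (3.3), and (3.4) for $t=t'$. To compare two times, average over a $y$ interval of length $|t-t'|$. ∎

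We set
$$Z(t,y)=\|u_y\|^2+\tilde\sigma_t^2,\qquad \mathcal C(t,y)=\int\big(K(x-\tilde\sigma)\tilde w^3+\tfrac12\tilde w^4\big)dx .$$

**Lemma 3.2.** *We have $S=S_0+\frac14\square_y\|\tilde w\|^2+\mathcal C$, with $\frac14Z\le S_0\lesssim Z$.*

*Proof.* Center $K$ and $H$ at $\tilde\sigma$. Then $\square_yu=-H\tilde w-6K\tilde w^2-2\tilde w^3$ and $\|q\|^2=\langle H\tilde w,\tilde w\rangle+\int(4K\tilde w^3+\tilde w^4)dx$. Pair the equation with $\tilde w$. By (3.2) and $\langle\partial u,\tilde w\rangle=\frac12\partial\|\tilde w\|^2$,
$$\tfrac12\square_y\|\tilde w\|^2=\|u_t\|^2-\|u_y\|^2-\mu(\tilde\sigma_t^2-\tilde\sigma_y^2)-\|q\|^2-2\mathcal C .$$
So the formula holds with $S_0=\|u_y\|^2+\frac\mu2(\tilde\sigma_t^2-\tilde\sigma_y^2)$. Since $\|K'\|^2=\frac43$, (3.2) gives $\frac\mu2\tilde\sigma_y^2\le(\frac12+O(\epsilon))\|u_y\|^2$. ∎

For the equations we need a smooth interface. Let $\sigma$ be the convolution of $\tilde\sigma$ with a mollifier supported in the unit disc of the $(t,y)$ plane. Set
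$$z=x-\sigma(t,y),\qquad w=u-K(z).$$
From now on $K,\phi,g,V$ and the coefficients of $A$ and $H$ are evaluated at $z$. Bounds (3.3)–(3.4) hold for $w$ and $\sigma$, and $|\sigma-\tilde\sigma|\lesssim\epsilon$. For $1\le k\le3$, $|\partial^k\sigma(t,y)|^2$ is bounded by a constant times the integral of $Z$ over the unit disc centered at $(t,y)$. In particular $|\partial^k\sigma|\lesssim\epsilon$.

Let $\Omega=I\times J$ be a rectangle in the $(t,y)$ plane with sides at least 1. Norms over $\Omega$ include all $x\in\mathbb R$. Set
$$X=X(\Omega)=\|w\|_{L^4(\Omega)}^2,\qquad Y=Y(\Omega)=\Big(\int_{\Omega+[-2,2]^2}Z\Big)^{1/2}.$$
Then, for $1\le k\le 3$,
$$\|\sigma-\tilde\sigma\|_{L^2(\Omega)}+\|\partial^k\sigma\|_{L^2(\Omega)}+\|\partial^k\sigma\|_{L^2_tL^\infty_y(\Omega)}\lesssim Y.\tag{3.5}$$

Define
$$b=\tfrac34\langle w,K'\rangle,\qquad a=\langle w,\phi\rangle,\qquad\Psi=(1-\partial_x^2)^{-1}Aw .$$
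The operator $(1-\partial_x^2)^{-1}A$ is a finite sum of operators $M\circ g$. So $|a|+|b|+\|\Psi\|_{L^p_x}\lesssim\|w\|_{L^p_x}$ for $p=2,4$. The orthogonality of $\tilde w$ gives $|b|\lesssim|\sigma-\tilde\sigma|$. By Lemma 2.1,
$$w=bK'+a\phi+\sum_{j=0}^2g_jM_j\Psi,\qquad M_j=\partial_x^j(4-\partial_x^2)^{-1}.\tag{3.6}$$

**Lemma 3.3.** *We have*
$$(\square+4)\Psi=-(1-\partial_x^2)^{-1}A(6Kw^2+2w^3)+\mathcal N.\tag{3.7}$$
*Here $\mathcal N$ is a finite sum of terms $M\partial^k(\varsigma Vw)$, with $k\le1$, and $\varsigma\varsigma'V$, where $\varsigma,\varsigma'$ are of the form $\partial\sigma$, $\partial^2\sigma$ or $\partial\sigma\,\partial\sigma$. The norms of $(\Psi,\Psi_t,\Psi_{tt})$ in $H^1\times L^2\times H^{-1}$ and of $(a,a_t)$ in $L^2_y$ are $O(\epsilon)$, uniformly in $t$. Moreover, in $L^2(\Omega)$,*
$$w_y,\ \Psi_y,\ a_y=O(Y),\qquad \langle z\rangle^2\mathcal N=O(\epsilon Y),\qquad w^3=O(\epsilon X),$$
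$$(\square+4)\Psi,\ (\square_y+3)a=O(X+\epsilon Y).$$

*Proof.* The equation for $w$ is
$$(\square_y+H)w=-6Kw^2-2w^3+K'\square_y\sigma-K''(\sigma_t^2-\sigma_y^2).\tag{3.8}$$
Apply $A$, which kills $K'$, and use
$$[\square_y,A]w=6\partial_t(K_tw_x)-6\partial_y(K_yw_x)-3(\square_yK)w_x .$$
Writing $Vw_x=\partial_x(Vw)-V'w$, we get (3.7). Pairing (3.8) with $\phi\perp K'$ gives the equation for $a$, with the extra terms $2\langle w_t,\phi_t\rangle-2\langle w_y,\phi_y\rangle+\langle w,\square_y\phi\rangle$.

In each term containing $\varsigma$ we use (3.5) for $\varsigma$ and (3.3) for the other factor. The bound on $w^3$ follows from the Gagliardo–Nirenberg inequality $\|w\|_{L^6}^3\lesssim\|w\|_{L^4}^2\|w\|_{H^1}$ on $\mathbb R\times J$. The remaining bounds follow from (3.3), (3.5) and the equations. ∎

## §4 Linear estimates

In this section $\sigma$ is any smooth function with $|\partial\sigma|+|\partial^2\sigma|\lesssim\epsilon$. The variables dual to $(t,x,y)$ are $(\tau,\xi,\eta)$, and *spectrum* means support of the Fourier transform.

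Fix an even $\beta\in C_0^\infty([-2,2];[0,1])$ equal to 1 on $[-1,1]$, and $\kappa=10^{-3}$. Set
$$P=\beta(D_y/\kappa),\quad P_<=\beta(D_x/\kappa),\quad P_>=1-P_<,\quad\Pi=\beta(20(\square_x+4)).$$
Let $\Theta$ be a smooth even multiplier in $t$, equal to 1 for $1.7\le|\tau|\le2.05$ and supported in $1.65\le|\tau|\le2.1$. For $L\in\mathbb R$ let
$$F_L(r)=\|\langle z-L\rangle^{-1}\langle D_x\rangle^{1/2}P_>r\|_2 .$$

We use freely that pseudodifferential operators of order 0 in $x$ are bounded on $L^p$, $1<p<\infty$, and on polynomially weighted $L^2$ spaces. Since $\sigma$ is Lipschitz, convolutions in $t$, $x$ or $y$ with rapidly decreasing kernels are bounded on $L^2$ with any weight $\langle z-L\rangle^k$, uniformly in $L$.

We quote two results. By Strichartz [St], a solution of $(\square+4)f=h_1+h_2$ in $\mathbb R^{1+2}$ satisfies
$$\|f\|_4\lesssim\|(f,f_t)(t_0)\|_{H^{1/2}\times H^{-1/2}}+\|h_1\|_{L^1_tH^{-1/2}}+\|h_2\|_{4/3}.\tag{4.1}$$
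By Christ and Kiselev [CK], an operator valued kernel $k(t,t')$ that is bounded from $L^2_{t'}$ to $L^4_t$ remains so when restricted to $t'<t$.

**Lemma 4.1.** *We have:*

1. $\|f\|_4\lesssim\|\langle\square\rangle f\|_2$.
2. $\|\langle z-L\rangle^{-1}\langle D_x\rangle^{1/2}f\|_2\lesssim\|\langle\square_x\rangle f\|_2$.
3. *$\Pi$ is bounded on $L^4$, and $\Pi f\,\Pi\tilde f$ has spectrum in $|4+\xi^2-\tau^2|\ge1$.*

*Proof.* (1) We have $(1+\square^2)^{-1}=\frac12\int e^{-|s|}e^{is\square}ds$. The kernel of $e^{is\square}$ on $\mathbb R^3$ is $O(|s|^{-3/2})$. So its norm from $L^{4/3}$ to $L^4$ is $O(|s|^{-3/4})$, which is locally integrable. The claim follows by $TT^*$.

(2) We prove the dual inequality. For $\langle\xi\rangle\approx k$ we have $\langle\tau^2-\xi^2\rangle^{-1}\lesssim\sum_\pm\langle k(\tau\pm\xi)\rangle^{-1}$. The operator $(1+k(\partial_t\pm\partial_x))^{-1}$ is a convolution along null lines, with a kernel of $L^2$ norm $O(k^{-1/2})$. Along these lines $|dz/dt|\ge\frac12$, so the $L^1$ norm of $h$ is bounded by the $L^2$ norm of $\langle z-L\rangle h$. Hence the Littlewood–Paley pieces in $x$ satisfy
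$$\|\langle\square_x\rangle^{-1}\langle D_x\rangle^{1/2}h_k\|_2\lesssim\|\langle z-L\rangle h_k\|_2 .$$
Now square and sum.

(3) The symbol of $\Pi$ is a $C_0^\infty$ function of $(\tau-\xi)(\tau+\xi)$. So it satisfies the Marcinkiewicz conditions [S] in these two variables. If two timelike vectors have Minkowski lengths $m_1,m_2$, the Minkowski square of their sum is either at least $(m_1+m_2)^2$ or at most $(m_1-m_2)^2$. Here $m_j^2\in[3.9,4.1]$, and the claim follows. ∎

Let $m=\langle D_x\rangle^{-1/2}P_>$ and let $\ell$ be a large constant. Define $\psi(z)$ by $\psi'=\langle(z-L)/\ell\rangle^{-2}$, with $\psi(-\infty)=0$ if $L\ge0$ and $\psi(+\infty)=0$ if $L<0$. Then
$$|\psi|+\psi'\lesssim\langle z\rangle/\langle L\rangle.\tag{4.2}$$
The operator $\mathcal T_L=m(\psi\partial_x+\frac12\psi')m$ has order 0. It is bounded on $L^2$, $L^4$ and $H^{1/2}(\mathbb R^2)$, uniformly in $L$ and $t$.

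**Lemma 4.2.** *Let $r\in L^2$ be real, with spectrum in $|\eta|\le2\kappa$ and with $h=(\square+4)r\in L^2$. Then*
$$F_L(r)^2\lesssim\Big|\int h\,\mathcal T_Lr\Big|+\epsilon\|mh\|_2^2 .$$

*Proof.* By mollification and Lemma 4.1(2) we may assume $r\in H^\infty$. With $f=mr$, integration by parts gives
$$\int h\,\mathcal T_Lr=\int\psi'f_x^2-\frac14\int\psi'''f^2+\int(\sigma_tf_t-\sigma_yf_y)\big(\psi'f_x+\tfrac12\psi''f\big).$$
Because of the spectrum of $f$, both $f$ and $f_y$ are convolutions of $f_x$ with rapidly decreasing kernels. So $\int\psi'(f^2+f_y^2)\lesssim\int\psi'f_x^2$, uniformly in $\ell\ge1$. Multiplying $(\square+4)f=mh$ by $\psi'f$ we get $\int\psi'f_t^2\lesssim\int\psi'f_x^2+\|mh\|_2^2$. Since $|\psi'''|\lesssim\ell^{-2}\psi'$, the lemma follows for $\ell$ large and $\epsilon$ small. ∎

**Lemma 4.3.** *Let $r\in L^2$ and $(\square+4)r=h=h_1+h_2+h_3+h_4$, with $r$ and $h_j\in L^2$ real. Assume that $h_3$ has spectrum in $|4+\xi^2+\eta^2-\tau^2|\ge\frac1{10}$ and $h_4$ in $|\eta|\le2\kappa$. Set*
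$$n_1=\|h_1\|_{L^2\cap L^1_tH^{-1/2}},\quad n_2=\|h_2\|_{4/3},\quad n_3=\|h_3\|_2,\quad n_4=\|\langle z\rangle^2h_4\|_2+\|\Theta h_4\|_{4/3}.$$
*Then*
$$\|r\|_4\lesssim n_1+n_2+n_3+n_4.\tag{4.3}$$
*If in addition $r$ and $h_3$ have spectrum in $|\eta|\le2\kappa$, and $\|r\|_{L^\infty_tH^{1/2}}\lesssim\epsilon$, then*
$$F_L(r)^2\lesssim\epsilon n_1+n_2\|r\|_4+(n_1+n_2+n_3)n_3+\epsilon\|h\|_2^2+\langle L\rangle^{-1}n_4\,(F_0(r)+n_3).\tag{4.4}$$

*Proof.* For $\lambda>0$ let $G_\lambda=((\partial_t+\lambda)^2-\Delta+4)^{-1}$. Its symbol is bounded in modulus by that of $(\square+4)^{-1}$, so $G_\lambda h\to r$ in $L^2$ as $\lambda\to0$. Its kernel is the retarded one times $e^{-\lambda|t-t'|}$, and this factor is an average of characters of $t-t'$. So every bound below for the retarded propagator holds for $G_\lambda$, uniformly in $\lambda$.

The contributions of $h_1,h_2$ to (4.3) are bounded by (4.1), and that of $h_3$ by Lemma 4.1(1). Let $P'=\beta(D_x/2\kappa)$. Then $P'\Theta h_4$ is of the type of $h_2$, and $P'(1-\Theta)h_4$ is of the type of $h_3$.

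There remains $(1-P')h_4$, on which $P_>$ is the identity. Apply Lemma 4.2 to a free wave multiplied by a time cutoff with transitions of unit length. We get
$$\|\langle z\rangle^{-1}P_>e^{\pm it\sqrt{4-\Delta}}f\|_2\lesssim\|f\|_{L^2(\mathbb R^2)}$$
for $f$ with spectrum in $|\eta|\le2\kappa$. The dual of this inequality, (4.1) and the Christ–Kiselev lemma complete the proof of (4.3).

For (4.4), let $r'=r-(\square+4)^{-1}h_3$. By Lemma 4.1, the $L^2$, $L^4$ and $F_L$ norms of $r-r'$ are $O(n_3)$. Apply Lemma 4.2 to $r'$. The pairings of $\mathcal T_Lr'$ with $h_1$ and $h_2$ are $O(n_1(\epsilon+n_3))$ and $O(n_2(\|r\|_4+n_3))$. By (4.2), the pairing with $h_4$ is $O(\langle L\rangle^{-1}n_4F_0(r'))$. ∎

## §5 The main inequality

Let $\Omega=I\times J$, $X$ and $Y$ be as in §3. Let $\chi,\tilde\chi\in C_0^\infty(\Omega)$ be real, with $C^2$ norms below a fixed constant and with $\tilde\chi=1$ on the support of $\chi$. We measure the errors due to the cutoffs by
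$$B_0=\sum_{\theta\in\{\chi,\chi^2,\tilde\chi\}}\Big(\|[\square,\theta]\Psi\|_{L^2\cap L^1_tH^{-1/2}}+\|[\square_y,\theta]a\|_2+\|\theta_yw\|_2\Big),$$
and we set
$$B=B_0+(\epsilon B_0)^{1/2},\qquad D=X+Y+B .$$

**Proposition 5.1.** *If $D\le1$, then*
$$\Big|\int\chi\,\mathcal C\,dt\,dy\Big|\lesssim XD+\epsilon Y^2.\tag{5.1}$$
*For every $\delta>0$ there are $c_\delta,C_\delta>0$ such that, if $\epsilon+D\le c_\delta$, then*
$$\|\chi w\|_4^2\le\delta D+C_\delta B.\tag{5.2}$$
*The constants do not depend on $\Omega$.*

We prove (5.1) here and (5.2) in §6. Choose a smooth $\lambda(t)$ equal to $t$ on $I$, with $0\le\lambda'\le1$ and with $\lambda'=0$ at distance more than 1 from $I$. Replacing $\sigma(t,y)$ by $\sigma(\lambda(t),y)$ changes nothing on $\Omega$. So we may assume
$$\|\sigma_t\|_{L^2(\mathbb R\times J)}\lesssim Y.\tag{5.3}$$

Let $\theta\in\{\chi,\chi^2,\tilde\chi\}$. By Lemma 3.3,
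$$\|(\square+4)(\theta\Psi)\|_2+\|(\square_y+3)(\theta a)\|_2+\|\partial_y(\theta\Psi)\|_2+\|\partial_y(\theta a)\|_2\lesssim D.\tag{5.4}$$
By Plancherel's theorem this implies
$$\|(1-P)\theta\Psi\|_2+\|(1-\Pi)\theta\Psi\|_2+\|(1-\Theta)P_<\theta\Psi\|_2+\|(1-\Theta)\theta a\|_2\lesssim D.\tag{5.5}$$
Set
$$r=P(\chi\Psi),\qquad U=\|\chi\Psi\|_4\lesssim X^{1/2},\qquad D_1=D+F_0(r).$$
By Lemma 4.1(2), $D_1$ is finite.

**Lemma 5.2.** *If $f=\chi gMP_>\Psi$, then $\|f\|_4\lesssim U$ and $\|\langle z\rangle^{-1}f\|_2+\|(1-\Pi)f\|_2\lesssim D_1$.*

*Proof.* The first bound is clear. For the others, (5.5) allows us to replace $f$ by $gf_1$, with $f_1=MP_>r$. The weighted bound is then immediate. Next,
$$(\square_x+4)(gf_1)=g(\square_x+4)f_1+2\partial_t(g_tf_1)-2\partial_x(g_xf_1)-(\square_xg)f_1 .$$
The first term is $O(D)$ in $L^2$, by (5.4) and because $|\eta|\le2\kappa$ on the spectrum of $r$. In the other terms the coefficients are sums of bounded functions of $(t,y)$ times Schwartz functions of $z$. On the support of the symbol of $1-\Pi$,
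$$\frac{1+|\tau|+|\xi|}{|4+\xi^2-\tau^2|}\lesssim1+\frac{\langle\xi\rangle}{\langle\tau^2-\xi^2\rangle}.$$
By the dual of Lemma 4.1(2), these terms contribute at most a sum of norms $\|\langle z\rangle\langle D_x\rangle^{1/2}(Vf_1)\|_2\lesssim F_0(r)$. ∎

We rewrite (3.6) as $w=bK'+w_>+w_<$, where
$$w_>=\sum g_jM_jP_>\Psi,\qquad w_<=a\phi+\sum g_jM_jP_<\Psi .$$
Each term is $O(X^{1/2})$ in $L^4(\Omega)$. By (5.5),
$$\theta w_<=\phi\,\Theta(\theta a)+\sum g_j\,M_jP_<\Theta(\theta\Psi)+O_{L^2}(D).\tag{5.6}$$
We call $\Theta(\theta a)$ and $M_jP_<\Theta(\theta\Psi)$ *slow factors*. A slow factor vanishes for $y\notin J$ and has spectrum in $1.65\le|\tau|\le2.1$, $|\xi|\le2\kappa$.

For a bounded function $G$ with $G'$ Schwartz, let $\overline G=\beta(D_t/\kappa)[G(z)]$. By the fundamental theorem of calculus, $|G-\overline G|\lesssim\langle z\rangle^{-2}\,k*_t|\sigma_t|$ for some $k\in L^1(\mathbb R)$. By (5.3) and $|\sigma_t|\lesssim\epsilon$,
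$$\|\langle z\rangle(G-\overline G)\|_{L^4(y\in J)}\lesssim(\epsilon Y)^{1/2}.\tag{5.7}$$

**Lemma 5.3.** *We can write $\chi gw^2=q_2+q_3+q_4$, where $q_3$ has spectrum in $|4+\xi^2-\tau^2|\ge1$, $\Theta q_4=0$, and*
$$\|q_2\|_{4/3}\lesssim X^{1/2}D_1,\qquad\|q_3\|_2\lesssim X^{1/2}U,\qquad\|\langle z\rangle^2q_4\|_2\lesssim X .$$

*Proof.* Expand the square. The terms containing $b$ go into $q_2$, by (3.5). So does $\chi g\,a\phi\,w_>$, by the weighted bound in Lemma 5.2.

The other terms containing $w_>$ have the form $f\tilde f$, with $f$ as in Lemma 5.2 and $\tilde f=M\tilde\chi\Psi$. Write
$$f\tilde f=\Pi f\,\Pi\tilde f+\big[(1-\Pi)f\cdot\tilde f+\Pi f\cdot(1-\Pi)\tilde f\big].$$
By Lemma 4.1(3), Lemma 5.2 and (5.5), the first term goes into $q_3$ and the bracket into $q_2$.

There remains $g(\chi w_<)(\tilde\chi w_<)$. By (5.6) and (5.7), up to $O(X^{1/2}D)$ in $L^{4/3}$, it is a sum of terms $\overline Gf\tilde f$. Here $f$ and $\tilde f$ are slow factors with cutoffs $\chi$ and $\tilde\chi$. The time frequencies of these terms satisfy $|\tau|\le\frac12$ or $|\tau|\ge3$.

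If one of the factors comes from $a$, then $G$ is Schwartz and the term goes into $q_4$. Otherwise split $\overline G=P_>\overline G+P_<\overline G$. The first part decays rapidly in $z$, and its contribution goes into $q_4$. The contribution of the second part has $|\xi|\le6\kappa$, and goes into $q_3$. ∎

**Lemma 5.4.** *If $D\le1$, then $D_1\lesssim D$ and*
$$U^2\lesssim(\epsilon+D)D,\qquad F_L(r)\lesssim B+\big((\epsilon+D)^{1/4}+\langle L\rangle^{-1/2}\big)D.\tag{5.8}$$
*The same holds with $\chi^2$ in place of $\chi$.*

*Proof.* We apply Lemma 4.3 to $r$, using (3.7). We take $h_1=P[\square,\chi]\Psi$. The cubic term and the terms $PMq_2$ form $h_2$. The terms $PMq_3$ form $h_3$. The terms $PMq_4$ and $P\chi\mathcal N$ form $h_4$.

The operator $\Theta P\partial$ is bounded on $L^{4/3}$. So the form of $\mathcal N$ and (3.5) give $\|\Theta P\chi\mathcal N\|_{4/3}\lesssim YX^{1/2}+Y(\epsilon Y)^{1/2}$. Altogether,
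$$n_1\lesssim B_0,\quad n_2\lesssim X^{1/2}D_1,\quad n_3\lesssim X^{1/2}U\lesssim D,\quad n_4+\|h\|_2\lesssim D .$$
Now (4.4) yields
$$F_L(r)^2\lesssim B^2+X^{1/2}UD_1+\epsilon D^2+\langle L\rangle^{-1}DD_1.\tag{5.9}$$
For $L=0$ we get $F_0(r)^2\lesssim D(D+F_0(r))$, so $D_1\lesssim D$. Then (4.3) gives $\|r\|_4\lesssim D$.

By the Gagliardo–Nirenberg inequality at fixed time and (5.5), $\|(1-P)\chi\Psi\|_4^2\lesssim\epsilon D$. This proves the bound on $U$. Inserting it in (5.9) gives the bound on $F_L$. The argument applies equally to $\chi^2$. ∎

*Proof of (5.1).* Let $d=K(x-\tilde\sigma)-K(z)$, so that $\tilde w=w-d$ and $|d|\lesssim|\sigma-\tilde\sigma|e^{-|z|}$. The integrand of $\mathcal C$ differs from $Kw^3$ by $O(w^4+|d|w^2+|d|^3)$. This difference contributes $O(X^2+XY+\epsilon Y^2)$.

Now expand $\int\chi Kw^3$. The terms containing $b$, and those containing both $w_>$ and $a\phi$, are $O(XD)$ by (3.5) and Lemma 5.2.

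The other terms containing $w_>$ have the form $\int f_1f_2f_3$, with $f_1$ as in Lemma 5.2 and $f_2,f_3$ of the form $M\tilde\chi\Psi$. By Lemma 4.1(3), $\int\Pi f_1\,\Pi f_2\,\Pi f_3=0$. Since $\|(1-\Pi)f_j\|_2\lesssim D$, these terms are $O(XD)$.

Finally, by (5.6) and (5.7), $\int K(\chi w_<)(\tilde\chi w_<)^2$ equals $O(XD)$ plus a sum of integrals of $\overline G$ times three slow factors. These integrals vanish, because a product of three slow factors has $|\tau|\ge1.2$. ∎

## §6 Damping of the internal mode

We prove (5.2). For a small $\nu>0$ let
$$\alpha=\beta\big((D_t-\sqrt3)/\nu\big)\beta(D_y/\nu)(\chi a),\qquad\mathcal A=\|\alpha\|_4^2 .$$
The function $\chi a-\alpha-\bar\alpha$ is $O(C_\nu D)$ in $L^2$, by (5.4), and $O(\epsilon)$ in $L^\infty$. Similarly $\|\chi b\|_4^2\lesssim\epsilon Y$. Together with (5.8), this gives
$$\|\chi w-(\alpha+\bar\alpha)\phi\|_4^2\le C_\nu(\epsilon+D)D.\tag{6.1}$$
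So it suffices to bound $\mathcal A$. By Lemma 3.3 and (6.1),
$$(\square+4)(\chi^2\Psi)=-6(\alpha+\bar\alpha)^2(1-\partial_x^2)^{-1}A(K\phi^2)+O_{L^2}\big(B+C_\nu(\epsilon+D)^{1/2}D\big).\tag{6.2}$$

For $L$ large define the test function
$$\Phi=V_L(z)\,\bar\alpha^2,\qquad V_L(z)=e^{-i\sqrt8z}\,\big(\beta(D_z)\mathbf 1_{[-L,L]}\big)(z).$$
Since $\sqrt8>2+2\kappa$, we have $P_>\Phi=\Phi$. Comparing time frequencies, we see that $\int(\alpha+\bar\alpha)^2\bar\alpha^2\,dt\,dy=\mathcal A^2$. Also $\int V_L(1-\partial_x^2)^{-1}A(K\phi^2)\,dx\to\Gamma$ as $L\to\infty$. Multiply (6.2) by $\Phi$ and integrate. By Lemma 2.2,
$$\mathcal A^2\lesssim\Big|\int P_>(\chi^2\Psi)\,(\square+4)\Phi\Big|+C_L\big(B+C_\nu(\epsilon+D)^{1/2}D\big)\mathcal A.\tag{6.3}$$

We have $(\square+4)\Phi=\Phi_1+\Phi_2$, with
$$\Phi_1=-(V_L''+8V_L)\bar\alpha^2,\qquad\Phi_2=V_L(\square_y+12)\bar\alpha^2+[\square_y,V_L]\bar\alpha^2 .$$
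The spectrum of $\bar\alpha^2$ is within $O(\nu)$ of $(\tau,\eta)=(-2\sqrt3,0)$. Hence $\|\langle z\rangle\Phi_2\|_2\le C_L(\nu+\epsilon)\mathcal A$. By Lemmas 5.2 and 5.4, $\Phi_2$ contributes at most $C_L(\nu+\epsilon)D\mathcal A$ to (6.3).

The function $V_L''+8V_L$ and its derivative are $O(\sum_\pm\langle z\mp L\rangle^{-2})$, uniformly in $L$. So the pairing of $\Phi_1$ with $P_>P(\chi^2\Psi)$ is bounded by a constant times $\mathcal A\sum_\pm F_{\pm L}(P\chi^2\Psi)$. Its pairing with $P_>(1-P)(\chi^2\Psi)$ is bounded by a constant times
$$\|\partial_y(\chi^2\Psi)\|_2\,\|\partial_y\Phi_1\|_2\lesssim(\nu+\epsilon)D\mathcal A .$$
By (5.8) we conclude
$$\mathcal A\lesssim L^{-1/2}D+C_L\big(B+\nu D+C_\nu(\epsilon+D)^{1/4}D\big).$$
Given $\delta$, choose $L$ large, then $\nu$ small, then $c_\delta$ small. With (6.1) this proves (5.2), and so Proposition 5.1. ∎

## §7 The use of the transversal momentum

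A *scale* is a smooth function $T$ on $\mathbb R$ such that, for some $t_0$ and $T_0$,
$$T\approx T_0+|t-t_0|,\qquad|T'|\lesssim1,\qquad|T''|\lesssim1/T,$$
with fixed constants. Given a scale and $\gamma\in\{\frac12,\frac34\}$, set
$$\rho=T^\gamma,\qquad\omega=\frac\rho{\rho^2+y^2},\qquad\mathcal J(t)=\int\arctan(y/\rho)\,p\,dy,\qquad\mathcal D=Z+\|w\|_{L^4_x}^4 .$$
Note that $|\mathcal J|+\int\mathcal D\,dy\lesssim\epsilon^2$ for all $t$.

**Lemma 7.1.** *There are $c,C>0$ such that, for $T_0$ large and all $t_1<t_2$,*
$$c\int_{t_1}^{t_2}\!\!\int\omega\,\mathcal D\,dy\,dt\le\mathcal J(t_2)-\mathcal J(t_1)+C\epsilon^2T_0^{\gamma-1}.$$

*Proof.* Call $\mathcal S$ the double integral, which is finite. By (3.1),
$$\mathcal J'=\int\omega S\,dy-\frac{\rho'}\rho\int y\,\omega\,p\,dy .$$
The last term is bounded by $\frac18\int\omega Z\,dy+C\epsilon^2T^{\gamma-2}$. In the first we insert Lemma 3.2 and integrate $\square_y$ by parts. We have $|\square_y\omega|\lesssim T^{-3\gamma}$, and the boundary terms are $O(\epsilon^2T_0^{-\gamma})$. Since $\gamma\ge\frac12$,
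$$\frac18\int_{t_1}^{t_2}\!\!\int\omega Z\le\mathcal J(t_2)-\mathcal J(t_1)+\Big|\int_{t_1}^{t_2}\!\!\int\omega\,\mathcal C\Big|+C\epsilon^2T_0^{\gamma-1}.$$
It is therefore enough to prove, for one sufficiently small $\delta$, that
$$\Big|\int_{t_1}^{t_2}\!\!\int\omega\,\mathcal C\Big|+\int_{t_1}^{t_2}\!\!\int\omega\|w\|_{L^4_x}^4\le C\delta\,\mathcal S+C'_\delta\,\epsilon^2T_0^{-\gamma},\tag{7.1}$$
where $C$ is independent of $\delta$. Fix a large $N\ge(C_\delta/\delta)^2$. We take $T_0\ge N$, and $\epsilon$ small in terms of $\delta$ and $N$.

Cut $[t_1,t_2]$ into consecutive blocks $[s,s+T(s)/N]$, the last one possibly shorter. For each block, cut the $y$ axis into intervals $J$ of length $\rho_s=\rho(s)$, and let $J^\sharp=J+[-5\rho_s,5\rho_s]$. For each $J$, cut the block into consecutive intervals $I$ with
$$\int_{I\times J^\sharp}\mathcal D=N\epsilon^2,$$
except that the last integral may be smaller. On $(I+[-5,5])\times J^\sharp$ the weight $\omega$ is comparable to a constant $\omega_Q$, where $Q=I\times J$. Counting the last intervals separately, we get
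$$\sum_Q\omega_QN\epsilon^2\lesssim\mathcal S+N\epsilon^2\sum_{\text{blocks}}\rho_s^{-1}\lesssim\mathcal S+N^2\epsilon^2T_0^{-\gamma}.\tag{7.2}$$

Let $\Omega_k=(I+[-k,k])\times(J+[-k\rho_s,k\rho_s])$ for $k=1,3$. On these rectangles $X+Y\lesssim\sqrt N\epsilon$. We use cutoffs $\theta_1(t)\theta_2(y)$, where $\theta_1$ has two transitions of length $O(1)$ and $\theta_2$ varies on the scale $\rho_s$. We also allow a factor $\omega/\omega_Q$.

For such cutoffs $B\lesssim\epsilon$, with a constant independent of $N$. Indeed,
$$[\square,\theta]\Psi=2\theta_t\Psi_t-2\theta_y\Psi_y+(\square\theta)\Psi .$$
The functions $\theta_t$, $\theta_{tt}$ and $\theta_{yy}$ are $O(1)$ in $(L^1_t\cap L^2_t)L^\infty_y$. The time side of $\Omega_k$ is $O(\rho_s^2/N)$, so $\theta_y$ is $O(N^{-1/2})$ in $(L^2_t\cap L^\infty_t)L^\infty_y$. Hence $\theta_y\Psi_y$ is $O(N^{-1/2}Y)=O(\epsilon)$ in $L^2\cap L^1_tL^2$. The other terms of $B_0$ are treated in the same way.

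Apply (5.2) on $\Omega_3$, with $\chi=1$ on $\Omega_1$. By the choice of $N$,
$$X(\Omega_1)\lesssim\delta\sqrt N\epsilon+C_\delta\epsilon\lesssim\delta\sqrt N\epsilon .$$
Let $\chi_Q$ be the indicator of $Q$, mollified on the scale $\frac12$ in $t$ and $\rho_s/2$ in $y$. Apply (5.1) on $\Omega_1$ with $\chi=\chi_Q\,\omega/\omega_Q$. We obtain
$$\Big|\int\chi_Q\,\omega\,\mathcal C\Big|+\int_Q\omega\|w\|_{L^4_x}^4\lesssim\delta\,\omega_QN\epsilon^2 .$$
The sum of the $\chi_Q$ is the mollified indicator of $[t_1,t_2]$. Replacing it by the indicator costs $O(\epsilon^3T_0^{-\gamma})$. So (7.2) gives (7.1). ∎

First choose scales with $T(t)=t$ on $[t_1,t_2]$ and $T_0=t_0=t_1$. Lemma 7.1 shows that the bounded function
$$\mathcal J_*(t)=\int\arctan(y/t^\gamma)\,p\,dy$$
decreases by at most $C\epsilon^2t_1^{\gamma-1}$ after time $t_1$. So it has a limit as $t\to\infty$, and
$$\int_1^\infty\!\!\int\frac{t^\gamma}{t^{2\gamma}+y^2}\,\mathcal D\,dy\,dt<\infty.\tag{7.3}$$

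Next fix a large $T_0$. For $t_0\ge8T_0$ choose a scale such that
$$T=T_0\ \text{ for }|t-t_0|\le T_0,\qquad T(t_0/2)=t_0/2,\qquad T(2t_0)=2t_0.\tag{7.4}$$
Then $\mathcal J=\mathcal J_*$ at $t_0/2$ and at $2t_0$. Since $\mathcal J_*$ converges, Lemma 7.1 gives
$$\limsup_{t_0\to\infty}\int_{t_0/2}^{2t_0}\!\!\int\omega\,\mathcal D\,dy\,dt\lesssim\epsilon^2T_0^{\gamma-1}.\tag{7.5}$$

## §8 Decay on strips

**Lemma 8.1.** *If $t_n\to\infty$, then $\mathcal D(t_n+\cdot,\cdot)\to0$ in $L^1_{loc}(\mathbb R^2)$.*

*Proof.* Translate $t_n$ to the origin. In this section $\rho$ is a large number, and $Q_\rho=\{|t|\le\rho^2,\ |y|\le\rho\}$. Take $\gamma=\frac12$ and $T_0=\rho^2$ in (7.5). Since $\omega\approx1/\rho$ on $Q_\rho$,
$$\limsup_n\int_{Q_\rho}\mathcal D\lesssim\epsilon^2\quad\text{uniformly in }\rho .$$
So along a subsequence $\|w\|_{L^4_x}^4$ and $Z$ converge vaguely to finite measures on $\mathbb R^2$. Call their masses $X_\infty^2$ and $Y_\infty^2$. Both are $O(\epsilon^2)$, and we must show that they vanish. We write $o(1)$ for quantities that tend to 0 when first $n\to\infty$ and then $\rho\to\infty$. In particular $\int_{Q_{6\rho}\setminus Q_{\rho/2}}Z=o(1)$.

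By the 1D Gagliardo–Nirenberg inequality in $y$,
$$\int_{Q_\rho}\|w\|^6\lesssim\epsilon^4\int_{Q_\rho}\big(\|w_y\|^2+\rho^{-2}\|w\|^2\big)\lesssim\epsilon^6$$
for $n$ large. So we may assume that $\|w\|^6$ also converges vaguely to a finite measure. Apply Hölder's inequality separately on $Q_{\sqrt\rho}$ and on the rest of $Q_{5\rho}$. Since $|Q_{5\rho}|^{2/3}\approx\rho^2$,
$$\int_{Q_{5\rho}}\|\tilde w\|^2\le\int_{Q_{5\rho}}\|w\|^2=o(1)\,\rho^2.\tag{8.1}$$

Let $\chi_0=\beta(t/\rho^2)\beta(y/\rho)$ and $\chi_1=\partial_y(y\chi_0)$. Both equal 1 on $Q_\rho$. We use Proposition 5.1 with $\Omega=Q_{5\rho}$, with $\chi=\chi_0$ or $\chi_1$, and with $\tilde\chi=\beta(t/2\rho^2)\beta(y/2\rho)$.

We claim that $B=o(1)$. The commutators are $O(\epsilon/\rho)$ in $L^2$. By (8.1),
$$\|\theta_yw\|_2+\|(|\theta_{tt}|+|\theta_{yy}|)\Psi\|_{L^1_tL^2}=o(1).$$
By Lemma 3.3, $\|\theta_y\Psi_y\|_{L^1_tL^2}\lesssim\|\Psi_y\|_{L^2(\Omega\cap\{|y|\ge\rho\})}=o(1)$. Finally $\theta_t\Psi_t=f_t-\theta_{tt}\Psi$, with $f=\theta_t\Psi$, and
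$$\|f_t\|_{L^1_tH^{-1/2}}^2\lesssim\rho^2\|f\|_2\|f_{tt}\|_{L^2_tH^{-1}}\lesssim\rho^2\cdot\frac{o(1)}\rho\cdot\frac\epsilon\rho=o(1).$$
This proves the claim.

In the limit, (5.2) with $\chi_0$ gives $X_\infty\le\delta(X_\infty+Y_\infty)$. So $X_\infty\le2\delta Y_\infty$. On the other hand, testing (3.1) with $y\chi_0$ gives
$$\Big|\int\chi_1S\Big|=\Big|\int y\,\partial_t\chi_0\,p\Big|\lesssim\epsilon\Big(\int_{Q_{2\rho}\setminus Q_\rho}Z\Big)^{1/2}=o(1).$$
We insert Lemma 3.2. The term with $\square_y$ is $o(1)$ by (8.1), and the term with $\mathcal C$ is bounded by (5.1). In the limit,
$$Y_\infty^2\lesssim X_\infty(X_\infty+Y_\infty)+\epsilon Y_\infty^2\lesssim(\delta+\epsilon)Y_\infty^2 .$$
For $\delta$ and $\epsilon$ small we get $X_\infty=Y_\infty=0$. ∎

Set $s(t)=\sigma(t,0)$. By Lemma 8.1, $\partial\sigma$ and $\partial^2\sigma$ tend to 0 as $t\to\infty$, locally uniformly in $y$. In particular $s'(t)\to0$ and $\sigma(t,y)-s(t)\to0$. For every $\rho\ge R$,
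$$\sup_{|y|\le R}\|w\|^2\lesssim\epsilon^2/\rho+\epsilon\|w_y\|_{L^2(|y|\le\rho)} .$$
So the averages of $\|w\|_{L^2(|y|\le R)}$ over unit time intervals tend to 0. This norm is Lipschitz in $t$, so it tends to 0 itself. Since $w$ is bounded in $H^1$, (1.2) follows. Moreover $w(t)\to0$ in $L^p$ of every strip, for $2\le p<\infty$.

## §9 Decay of the local energy

It remains to exclude waves of high frequency that travel in the $x$ direction. We use a second multiplier, supported away from the interface. There the following bound applies; compare [Sc].

**Lemma 9.1.** *If $(\square+4)v=\mp6v^2-2v^3$, with data $O(\epsilon)$ in $H^1\times L^2$, then $\|v\|_4\lesssim\epsilon$.*

*Proof.* By conservation of energy, $(v,v_t)$ remains $O(\epsilon)$. Let $U$ be the $L^4$ norm of $v$ on a bounded time interval, and assume $U\le1$. Take time cutoffs $\chi,\tilde\chi$ equal to 1 on this interval, with transitions of unit length and $\chi\tilde\chi=\chi$. Let $\Pi'=\beta(20(\square+4))$. For $f=\chi v$ and $f=\tilde\chi v$, Lemma 4.1(1) gives
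$$\|(1-\Pi')f\|_{L^2\cap L^4}\lesssim\|(\square+4)f\|_2\lesssim\epsilon+U^2 .$$
By the argument of Lemma 4.1(3), the product $\Pi'(\chi v)\,\Pi'(\tilde\chi v)$ is a source of the type $h_3$. The rest of $\chi v^2$, and $\chi v^3$, are of the type $h_2$. So (4.3), with $r=\chi v$ and $h_1=[\square,\chi]v$, gives $U\lesssim\epsilon+U^2$. We conclude by continuity. ∎

Take a scale with $\gamma=\frac34$ and $T_0$ large. On $[t_1,t_2]$ let $c(t)$ satisfy
$$|c-s|\lesssim T^{1/2},\qquad|c'|\lesssim T^{-1/2},\qquad|c''|\lesssim T^{-3/2}.$$
Let $G$ be smooth and convex, with $G=0$ on $(-\infty,0]$ and $G'=1$ on $[1,\infty)$. Set
$$\lambda=\sqrt{\rho^2+y^2},\qquad \zeta_\pm=\frac{\pm(x-c)-\lambda}\rho,\qquad \mathbf n_\pm=(\pm1,-y/\lambda),\qquad\Xi=\rho\sum_\pm G(\zeta_\pm),$$
$$\mathcal I=-\int u_t\,\nabla\Xi\cdot\nabla u\,dx\,dy,\qquad\mathcal G=\sum_\pm\int\rho^{-1}G''(\zeta_\pm)\,(\mathbf n_\pm\cdot\nabla u)^2\,dx\,dy .$$

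**Lemma 9.2.** *We have $|\mathcal I|\lesssim\epsilon^2$ and*
$$\frac12\int_{t_1}^{t_2}\mathcal G\,dt\le\mathcal I(t_2)-\mathcal I(t_1)+C\int_{t_1}^{t_2}\!\!\int\omega Z\,dy\,dt+C\epsilon^2T_0^{-1/8}.$$

*Proof.* By (3.4), $|\sigma-c|\lesssim T^{1/2}+|y|^{1/2}\ll\lambda$. So $|z|\ge\lambda/2$ within distance $\rho/10$ of the region $\zeta_\pm\ge0$. There $v=u\mp1$ differs from $w$ by an exponentially small term. Hence $(v,v_t)$ is $O(\epsilon)$ in $H^1\times L^2$ of that set, for $T_0$ large. This bounds $\mathcal I$.

On each time interval of length $\rho/100$, cut off the data of $v$ and apply Lemma 9.1 with finite speed of propagation. On the part of the support of $\Xi$ where $T\approx T_1$ we obtain
$$\int v^4\lesssim\epsilon^4T_1^{1/4},\qquad\int v^2\lesssim\epsilon^2T_1,\qquad\text{hence}\quad\int\rho^{-1}(|v|^3+v^4)\lesssim\epsilon^3T_1^{-1/8}.\tag{9.1}$$

Conservation of momentum gives
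$$\mathcal I'=\int\Big(\nabla^2\Xi(\nabla u,\nabla u)-u_t\nabla\Xi_t\cdot\nabla u+\Delta\Xi\,\mathcal L\Big)dx\,dy,$$
where
$$\mathcal L=\tfrac12\big(u_t^2-|\nabla u|^2-(1-u^2)^2\big)=\tfrac14\square(v^2)+O(|v|^3+v^4).$$
We treat the three terms in turn.

The first term equals $\mathcal G-\sum_\pm\int G'(\zeta_\pm)\rho^2\lambda^{-3}u_y^2$, and $\rho^2\lambda^{-3}\le\omega$.

For the second, we have $\nabla\Xi=\sum_\pm G'(\zeta_\pm)\mathbf n_\pm$. Here $|\partial_t\zeta_\pm|\lesssim1/T$ on the support of $G''(\zeta_\pm)$, and $\partial_t\mathbf n_\pm=(0,O(\rho\omega/T))$. So the second term is bounded by $\frac12\mathcal G+\int\omega Z\,dy+C\epsilon^2\rho T^{-2}$.

In the third we integrate $\square$ by parts. We use $|\Delta\Xi|+|\Delta\Xi_t|\lesssim\rho^{-1}$ and $|\square\Delta\Xi|\lesssim\rho^{-3}$, and we sum (9.1) over dyadic $T_1\gtrsim T_0$. The total is $O(\epsilon^2T_0^{-1/8})$. ∎

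*Proof of (1.3).* Take first $T(t)=t$ and $c=s(0)$. By Lemma 9.2 and (7.3), the corresponding function $\mathcal I_*$ has a limit as $t\to\infty$.

Next take the scale (7.4). By (3.4) we can choose $c$ equal to $s(t_0)$ for $|t-t_0|\le t_0/4$, and equal to $s(0)$ at $t_0/2$ and $2t_0$. At these two times $\mathcal I=\mathcal I_*$. So Lemma 9.2 and (7.5) give
$$\limsup_{t_0\to\infty}\int_{|t-t_0|\le T_0}\mathcal G\,dt\lesssim\epsilon^2T_0^{-1/8}.\tag{9.2}$$

Let $t_n\to\infty$, and translate the point $(t_n,s(t_n),0)$ to the origin. By §8 and (3.8), the translates of $w$, $w_y$, $u_y$ and $\square w$ tend to 0 in $L^2_{loc}(\mathbb R^3)$. Along a subsequence, $(w_t\mp w_x)^2$ converges vaguely to a measure $m_\pm$. We have the identities
$$\tfrac12(\partial_t\pm\partial_x)(w_t\mp w_x)^2=\partial_y\big(w_y(w_t\mp w_x)\big)-\tfrac12(\partial_t\mp\partial_x)w_y^2+(w_t\mp w_x)\square w,$$
$$w_t^2-w_x^2=\tfrac12\square(w^2)+w_y^2-w\square w .$$
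By the first, $m_\pm$ is invariant under translations in the direction $(1,\pm1,0)$. By the second, $w_x^2$ converges to $\frac14(m_++m_-)$.

Fix $R\ge1$, and take $T_0$ so large that $\rho_0=T_0^{3/4}$ satisfies $10R\le\rho_0\le T_0/5$. On the support of $G''(\zeta_\pm)$ we have $u_x=w_x+O(e^{-\rho_0})$. So (9.2) gives
$$\int_{|t|<5\rho_0,\ |y|<2R}\rho_0^{-1}G''(\zeta_\pm)\,dm_\pm\lesssim\epsilon^2T_0^{-1/8}+Re^{-\rho_0}.$$
Along each line of direction $(1,\pm1,0)$ that meets $[-R,R]^3$, the integral of $\rho_0^{-1}G''(\zeta_\pm)$ over $|t|<5\rho_0$ equals 1. By the invariance of $m_\pm$,
$$m_\pm([-R,R]^3)\lesssim R\big(\epsilon^2T_0^{-1/8}+Re^{-\rho_0}\big).$$
Letting $T_0\to\infty$ we get $m_\pm=0$.

So $\nabla_{t,x,y}w$ and $\square w$ tend to 0 in $L^2_{loc}(\mathbb R^3)$. By the local energy inequality for $\square$, the translates of $(w,w_t)$ at time 0 tend to 0 in $H^1_{loc}\times L^2_{loc}$. Since $\partial\sigma\to0$ locally uniformly, this is (1.3) as $t\to+\infty$. Reversing time gives the limits as $t\to-\infty$, and Theorem 1.1 is proved. ∎
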